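# Special Lagrangian Fibrations near a Large Complex Structure Limit.

Claude

*Autonomous unpublished manuscript*

## §0. Introduction.

The Strominger–Yau–Zaslow conjecture [24] asks for a special Lagrangian torus fibration on a Ricci-flat Calabi–Yau manifold close to a large complex structure limit. Gross [8] and Goldstein [7] built special Lagrangian fibrations on non-compact manifolds with a torus action. A compact manifold of holonomy $SU(3)$ has no continuous symmetry, however, and Joyce [14] argued that the singular fibres of these examples will not survive a generic perturbation. Gross therefore closed [8] with a weaker proposal, his Conjecture 5.2: the moduli space of special Lagrangian tori, with its McLean metric, should have the same Gromov–Hausdorff limit as the manifold itself.

Much is now known about the smooth fibres. After Li's work on the Fermat family [16], Li [17] and Blum–Liu [2] showed that in any polarized maximal degeneration an open set of almost full volume is fibred. The global fibrations in the literature either come from hyperkähler rotation, as for K3 surfaces [10] and free quotients of $K3\times E$ [12], or use metrics which are degenerate [9] or not Ricci-flat [6]. Li [15] has constructed incomplete Ricci-flat models near the expected singular fibres. We know of no degeneration with holonomy $SU(3)$ along which the Ricci-flat metrics have been shown to admit a global fibration.

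This paper gives such a degeneration, a small resolution of the pencil
$$\sin w_0\,\sin w_1\,\sin w_2\,\sin w_3=1/t .$$
For every sufficiently small $t$, its Ricci-flat metric has a special Lagrangian torus fibration over $S^3$, singular fibres included (Theorem 1.3). The discriminant is a trivalent graph, and the local models are those of [8]. The comparison of limits in Gross's Conjecture 5.2 then follows for this family (Theorem 1.4).

We introduce the family in §1. In §2 we show that on every ball of a fixed radius the Ricci-flat metric is exponentially close to a $T^2$-invariant one. This needs no gluing construction and no model for the metric. It rests on estimates for harmonic functions, together with the averaging of potentials used in [16] and the regularity of optimal transport, applied to degenerations in [1]. The construction of [7] and [8] fibres each invariant metric, as we recall in §3.

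No amount of smallness would by itself answer Joyce's objection. Here it is answered by a finite symmetry: each nodal fibre has two branches, which are exchanged by a holomorphic reflection fixing their intersection. Thus the branches cannot separate (§4). In §5 we perturb the smooth fibres, uniformly as they degenerate, and in §6 we assemble the global fibration. The last section records what is left open.

## §1. The Family and the Main Theorems.

**Definition 1.1.** A *special Lagrangian fibration* on a compact Calabi–Yau threefold is a continuous surjection onto a topological $3$-manifold such that every fibre is the support of a connected special Lagrangian cycle, and the fibres over a dense open set are smooth tori.

Let $u_0,\dots,u_3$ be coordinates on $({\bf P}^1)^4$, and write $u_i=e^{\sqrt{-1}w_i}$ and $s_i=\sin w_i$. The map $u_i\mapsto s_i$ is a double cover of ${\bf P}^1$ branched at $\pm1$. For $0<|t|<1$ let $Y_0$ be the closure of $\{s_0s_1s_2s_3=1/t\}$ in the $s$-space $({\bf P}^1)^4$. Its inverse image is the hypersurface
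$$V_t=\Big\{t\prod(u_i^2-1)=16\prod u_i\Big\}.$$
The variety $Y_0$ is toric, with fan cut out on $\{\sum x_i=0\}\subset{\bf R}^4$ by the coordinate hyperplanes. Its toric divisors are $D_{ij}=\{s_i=0,\ s_j=\infty\}$. Eight of the maximal cones are smooth and six give nodes. Fix a projective small resolution $Y\to Y_0$ and an ample line bundle $\mathcal H$ on $Y$. Put
$$X_t=V_t\times_{Y_0}Y,\qquad \Omega=\sqrt{-1}\,\prod_{i=0}^3\tan w_i\cdot\frac{ds_1\wedge ds_2\wedge ds_3}{s_1s_2s_3},$$
and let $\varpi:X_t\to Y$ be the projection, which is finite of degree $16$.

Write $\epsilon=1/|\log|t||$ and $x_i=\epsilon\log|s_i|$, so that $\sum x_i=1$. Let $P$ be the simplex $\{x_i\ge0,\ \sum x_i=1\}$, and $\nu$ the probability measure proportional to $|\Omega\wedge\bar\Omega|$. Throughout, $C$ denotes constants independent of $t$.

**Proposition 1.2.** *$X_t$ is a smooth simply connected threefold of Euler number $64$, and $\Omega$ is holomorphic and nowhere zero. The monodromy about $t=0$ is maximally unipotent. As $t\to0$, the measure $x_*\nu$ tends to normalized Lebesgue measure on $P$, and for $r>0$*
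$$\nu\{\min_i x_i\le r\}\le C(r+\epsilon),\qquad \nu\{|s_i|\le r\}\le Cr. \tag{1.1}$$

Proof. On a boundary orbit of $Y$ at most two of the $s_i$ are finite and non-zero, and these are independent characters. On the open orbit any three are independent, and all four cannot equal $\pm1$. So the branch divisors and the toric boundary together have normal crossings, and $X_t$ is smooth. The pole of the toric $3$-form along $D_{ij}$ is cancelled by $\tan w_i$, and the poles of $\tan w_i$ are cancelled by the ramification.

The hypersurface $V_t$ is simply connected by the Lefschetz theorem, hence so is $X_t$. It has $96$ nodes and its smoothing has Euler number $-128$. This gives $-128+192=64$.

Where $x_0$ is the largest coordinate, $\Omega=\sqrt{-1}\tan w_0\,dw_1\wedge dw_2\wedge dw_3$ and $|\tan w_0|\to1$. The area of $\{|\sin w|\le r\}$ in ${\bf C}/2\pi{\bf Z}$ is $O(r^2)$ for $r\le1$ and $4\pi\log r+O(1)$ for $r\ge1$. Integration gives the assertions about $\nu$, and shows that $\int|\Omega\wedge\bar\Omega|$ has order $\epsilon^{-3}$. This growth is equivalent to maximal unipotency (see [18], §§1–2). $\bullet$

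Let $\omega$ be the Ricci-flat Kähler form in the class $\pi\epsilon\,c_1(\varpi^*\mathcal H)$, and $g$ its metric, which has holonomy $SU(3)$. By [18], Theorem 1.1, its diameter lies between $C^{-1}$ and $C$.

**Theorem 1.3.** *For all sufficiently small $t\ne0$, after multiplying $\Omega$ by a constant phase, $(X_t,\omega,\Omega)$ has a special Lagrangian fibration $f:X_t\to B_t\cong S^3$. Its discriminant $\Delta$ is a trivalent graph with $32$ vertices, and:*

1. *Over $B_t\setminus\Delta$, $f$ is a smooth bundle of $3$-tori, whose homology class is invariant under the monodromy about $t=0$.*
2. *A fibre over an edge of $\Delta$ consists of two smooth copies of $S^1\times S^2$ meeting cleanly in two circles.*
3. *A fibre over a vertex is a $3$-torus with two parallel $2$-tori collapsed to points. It is smooth away from these points.*
4. *Near every fibre, $f$ differs by a bi-Lipschitz homeomorphism from a $T^2$-invariant fibration as in [8], Theorem 1.2.*

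The normalized *McLean metric* gives a normal deformation $V$ of a special Lagrangian $L$ the squared length ${\rm vol}(L)^{-1}\int_L|V|^2$.

**Theorem 1.4.** *$B_t\setminus\Delta$ is a connected component of the moduli space of smooth special Lagrangian tori in $X_t$, and $B_t$ is its completion in the McLean metric. The Gromov–Hausdorff distance between $B_t$ and $(X_t,g)$ tends to zero as $t\to0$.*

We shall work in the following charts. A maximal cone of $Y$ is a set $E$ of three pairs $(i,j)$. The first entries form a set $I$ and the second entries form its complement $J$. The affine chart ${\bf C}^E\subset Y$ has coordinates $z_e$, monomials in the $s_i$, with
$$s_i=\prod_{e=(i,\cdot)}z_e\quad(i\in I),\qquad 1/s_j={\rm const}\cdot\prod_{e=(\cdot,j)}z_e\quad(j\in J).$$
One element of $I$ occurs in $k=4-|I|$ pairs and the others occur once. Write $w$ and $s$ for the $w_i$ and $s_i$ of that element. Adjoining the $w_i$, $i\in I$, gives the manifold
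$$Z=\{z_1\cdots z_k=\sin w\}\times({\bf C}/2\pi{\bf Z})^{3-k}.$$
A torus $T=T^{k-1}\times T^{3-k}$ acts on $Z$. It rotates $z_1,\dots,z_k$ with fixed product and translates the last factor by real vectors.

The set $\{|s_j|>2,\ j\in J\}\subset Z$ embeds in $X_t$ once we choose each $u_j$ near $0$ or near $\infty$. Let $Z'$ be its largest $T$-invariant subset. There
$$\Omega=\prod_{j\in J}(1-s_j^{-2})^{-1/2}\,\Omega_0, \tag{1.2}$$
where $\Omega_0$ is $T$-invariant and its contraction with an integral basis of $\mathfrak t={\rm Lie}\,T$ is $\pm dw$.

Finally, let $\Gamma$ be generated by the $2$-torsion subgroup $T[2]$ and by
$$\sigma:(z_1,w)\mapsto(-z_1,-w),\qquad \tau:(z_1,w)\mapsto(-z_1,w+\pi).$$
These maps commute with $T$. They extend to automorphisms of $X_t$ covering $2$-torsion translations of $Y$, so they preserve $\omega$. We have $\sigma^*\Omega=-\Omega$, while $\tau$ and $T[2]$ preserve $\Omega$.

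## §2. Approximate Torus Actions.

Since $g$ is Ricci-flat with bounded diameter, $\nu(B_r)\ge r^6/C$ for $r\le1$. The following standard estimates also hold with uniform constants (see [5], [22]). Here $\triangle$ is the Laplacian and $u$ is defined on $B_{2r}$.

- The *gradient estimate*: $|\nabla u|\le C(r^{-1}\sup|u|+r\sup|\triangle u|)$ on $B_r$.
- The *mean value inequality* for non-negative subharmonic functions.
- The *weak Harnack inequality*: if $u\ge0$ and $\triangle u\le M$ with $M\geq 0$, then the mean of $u$ on $B_r$ is at most $C(\inf_{B_r}u+Mr^2)$.

**Lemma 2.1.** *There is an $r_0>0$ such that, for small $t$, every ball of radius $r_0$ in $X_t$ lies in $\varpi^{-1}({\bf C}^E)$ for some $E$.*

Proof. It is enough to argue along a sequence $t\to0$, and we may pass to subsequences. The form $\omega$ descends to $Y$. On the open torus it is $\sqrt{-1}\partial\bar\partial\phi$, where $\phi$ is continuous and, for each $t$, $\phi-\max_{m\in Q}\langle m,x\rangle$ is bounded. Here $Q$ is the polytope of $\mathcal H$, and $x$ is measured from the barycentre of $P$.

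Let $K_t(x)$ and $\bar K_t(x)$ be the maximum and the mean of $\phi$ on the compact torus orbit over $x$. Both are convex, with subgradients in $Q$. Normalize $\phi$ so that $K_t$ vanishes at the barycentre. Apply the sub-mean value inequality on a ball of fixed radius in the coordinates $\log s_i$, centred where the maximum is attained. This gives $K_t-\bar K_t\le C\epsilon$. So we may assume that $K_t$ and $\bar K_t$ converge locally uniformly to a convex function $K$, and then $\phi-K(x)\to0$ in $\nu$-measure.

Over compact subsets of the interior of $P$, the measure $\nu$ is torus invariant up to a factor $1+o(1)$. The Calabi–Yau equation and the concavity of $\det^{1/3}$ therefore give
$$\det D^2\bar K_t\ge(1-o(1))\,{\rm vol}(Q)/{\rm vol}(P)$$
there. Since $\partial K(P)\subset Q$, equality holds in the limit. Thus $\nabla K$ is the optimal transport between the uniform measures on $P$ and $Q$.

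Caffarelli's boundary theorem for bounded convex domains ([3]; see [13], §3, or [1], Theorem 1.1) says that $K^*(m)=\max_{x\in P}(\langle m,x\rangle-K(x))$ is strictly convex on the closed polytope $Q$. Hence for each $x\in P$ the function
$$D(m,x)=K(x)+K^*(m)-\langle m,x\rangle\ge0$$
vanishes for at most one $m\in Q$.

For $m\in Q$ put $G_m=\langle m,x\rangle-K^*(m)-\phi$. This extends to an $\omega$-plurisubharmonic function on $X_t$, so $\triangle G_m\ge-C$. Outside a set of measure $o(1)$ we have $x\in P$ and $G_m=-D(m,x)+o(1)$, uniformly in $m$. The weak Harnack inequality at a maximum point gives $\max G_m\le Cr^2+o(1)$ for every fixed $r$. So $G_m\le o(1)$ everywhere.

For $p$ over the open torus choose $m(p)\in\partial K_t(x(p))$. As $\phi\le K_t(x)$, we have $G_{m(p)}(p)\ge-o(1)$. Suppose $p$ and $p'$ lie in a ball of radius $r$. Applying the weak Harnack inequality to both functions, we find an $x\in P$ with
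$$D(m(p),x)+D(m(p'),x)\le Cr^2+o(1).$$
By compactness, $|m(p)-m(p')|$ is as small as we please if first $r$ and then $t$ are small.

If the ball meets $\varpi^{-1}(D_{ij})$, it contains points with $m(p)$ arbitrarily near the corresponding facet of $Q$. So for small $r$ the facets which arise in this way have a common vertex. This vertex gives $E$. $\bullet$

From now on $U$ is such a ball. We shall shrink it by a fixed factor finitely many times without comment. Put
$$\lambda=\log(1/\epsilon),\qquad \eta=\exp(-\epsilon^{-1/2}).$$
We write $A\lesssim A'$ for $A\le\lambda^CA'$, and $A\approx A'$ if also $A'\lesssim A$. In estimates on derivatives, $C$ may depend on the order. Only a fixed finite number of derivatives will be used.

**Lemma 2.2.** *On $U$ we have $|s_j|\ge e^{1/(C\epsilon)}$ for $j\in J$, so we may regard $U$ as a subset of $Z$. For each $p\in U$ there are positive numbers $M_e\ge|z_e(p)|$, with*
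$$\prod_{e=(i,\cdot)}M_e=C_0\,e^{|{\rm Im}\,w_i(p)|}\qquad(i\in I)$$
*for a fixed constant $C_0$, which have the following property. Let*
$$g_p=\sum_{i\in I}|dw_i|^2+\sum_{e\in E}M_e^{-2}|dz_e|^2 .$$
*On a $g_p$-ball of radius $\lambda^{-C}$ about $p$, we have $\epsilon^{-2}g\approx g_p$, and the $g_p$-derivatives of $\epsilon^{-2}g$ are $\lesssim1$.*

Proof. By (1.1) the negative part of each $x_i$ has integral $O(\epsilon)$. Since $\sum x_i=1$, each $x_i$ is bounded in $L^1(\nu)$.

For $j\in J$ the function $x_j$ is superharmonic on $U$. The mean value inequality for its negative part gives $x_j\ge-C\epsilon$. The weak Harnack inequality and (1.1) then give $x_j\ge1/C$.

For $i\in I$ the function $\epsilon\,{\rm Im}\,w_i$ is harmonic on $U$ and bounded in $L^1(\nu)$. Hence $|\nabla w_i|\le C/\epsilon$.

Fix $i\in I$ and let $e$ run over the pairs $(i,\cdot)$. Let $h^e_r$ be the least harmonic majorant of $\epsilon\log|z_e|$ on $B_r(p)$. Then $h_r=\sum_eh_r^e$ is the least harmonic majorant of $x_i$. Put $\ell=\epsilon|{\rm Im}\,w_i(p)|$. Since $x_i\le\epsilon|{\rm Im}\,w_i|$, we have $h_r\le\ell+Cr$.

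By (1.1), $B_{r/2}(p)$ contains a point where $|s_i|\ge r^6/C$. If $r\ge\epsilon$, then $x_i\ge\ell-C\lambda r$ at that point. The Harnack inequality gives $|h_r-\ell|\le C\lambda r$ on $B_{r/2}(p)$. Therefore on this ball
$$0\le h^e_{2r}-h^e_r\le h_{2r}-h_r\le C\lambda r,$$
and so $|\nabla(h^e_{2r}-h^e_r)|\le C\lambda$ on $B_{r/4}(p)$.

When $r$ is comparable to $r_0$, the $L^1$ bounds give $|\nabla h^e_r|\le C$ on $B_{r/4}(p)$. Summing over dyadic scales, we get $|\nabla h^e_\epsilon|\le C\lambda^2$ on $B_{\epsilon/4}(p)$. Take $M_e=\exp(h^e_\epsilon(p)/\epsilon)$. The product of these is at most $C_0e^{\ell/\epsilon}$, and we enlarge one of them to get equality. Then $|z_e|\le CM_e$ on $B_{\epsilon/\lambda^2}(p)$. On half of this ball the gradient estimate gives
$$g\ge C^{-1}\lambda^{-4}\epsilon^2g_p .$$

In the coordinates $z_e/M_e$ and $w_i$, the manifold $Z$ is defined by $\prod(z_e/M_e)=\sin w_i/\prod M_e$. Near $p$ these equations have bounded derivatives. Their differentials are bounded below, because $|\sin w_i|+|\cos w_i|\ge e^{|{\rm Im}\,w_i|}$. So $g_p$ has bounded geometry there, and the residue form $\Omega_0$ has $g_p$-norm between $C^{-1}$ and $C$.

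The volume form of $g$ is comparable to $\epsilon^6|\Omega\wedge\bar\Omega|$. Hence the lower bound on $g$ implies $g\le C\lambda^8\epsilon^2g_p$. Finally, the interior derivative estimates for a Ricci-flat Kähler metric depend polynomially on such bounds and on the inverse radius ([23], Corollary 1.2, applied to a stationary flow). $\bullet$

The generators of $T$ have bounded $g_p$-norm at $p$. So $T$-orbits have diameter $\lesssim\epsilon$, and we may assume $U\subset Z'$. Let $m$ be the vertex of $Q$ given by $E$. Then $\phi_E=\phi-\langle m,x\rangle$ is a smooth $\Gamma$-invariant potential for $\omega$ on $Z'$. Let $\phi_0$ be its average over $T$, and $\omega_0=\sqrt{-1}\partial\bar\partial\phi_0$.

Let $X^{gen}=\{\min_i x_i\ge\epsilon^{1/4}\}$. The action of the compact torus $T^3$ of $Y$ lifts to a neighbourhood of $X^{gen}$.

**Proposition 2.3.** *Measure derivatives in the metric $\epsilon^{-2}g$. On $U$, the function $\epsilon^{-2}(\phi_E-\phi_0)$ and its derivatives are $\lesssim\eta$. On $X^{gen}$ the same holds with $T^3$ in place of $T$.*

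Proof. The weak Harnack inequality bounds $G_m$, and so $\phi_E$, in $L^1(\nu)$. Now $\phi_E$ is bounded below and has constant positive Laplacian. Hence it is bounded on $U$, and so is its gradient.

Let $\xi$ be a generator of $T$ and $u=\xi\phi_E$. Differentiating the Calabi–Yau equation and using (1.2) and Lemma 2.2 gives $|\triangle u|\le e^{-1/(C\epsilon)}$. Also, $u$ has mean zero on each orbit. So at any point $p$,
$$|u(p)|\lesssim\epsilon\sup_{T\cdot p}|\nabla u|.$$
Apply the gradient estimate on balls of radius $r=\lambda^{C}\epsilon$, with $C$ large. We get
$$|u(p)|\le\tfrac12\sup_{B_{3r}(p)}|u|+e^{-1/(C\epsilon)} .$$
This can be iterated $\gtrsim1/\epsilon$ times. Hence $|u|$, and so $|\phi_E-\phi_0|$, is less than any fixed power of $\eta$. Interpolation with the bounds of Lemma 2.2 controls the derivatives.

About a point of $X^{gen}$ there is a ball of radius $\epsilon^{1/4}/C$ on which $\min x_i\ge\epsilon^{1/4}/2$. There the generators of $T^3$ have bounded $g_p$-norm, and they preserve $\Omega$ up to a relative error $O(\exp(-\epsilon^{-3/4}))$. The same argument applies, with $\gtrsim\epsilon^{-3/4}$ iterations. $\bullet$

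## §3. The Invariant Fibrations.

In §§3–5 we multiply $\omega$, $\omega_0$ and $\phi_0$ by $\epsilon^{-2}$, and measure everything with the metric of $\omega_0$. Thus $U$ has radius of order $1/\epsilon$, and $|\Omega_0|\approx1$.

Let $\mu:Z'\to\mathfrak t^*$ be the moment map defined by $\phi_0$, and write $w=\theta+\sqrt{-1}\,b$. By [8], Theorem 1.2, the fibres of
$$F=(\mu,b)$$
are special Lagrangian for $\omega_0,\Omega_0$. We need quantitative information about them.

The set $Z'$ meets each orbit of the complexified torus in a logarithmically convex set, on which $\phi_0$ is strictly convex. For $k=3$, write $\mu=(\mu_1,\mu_2,\mu_3)$ modulo the diagonal. For $k=2$, write $\mu_2-\mu_1$ for the moment map of the circle rotating $z_1,z_2$. Over $s=0$, the set $Z'$ is stable under shrinking the $z_e$, and so the coordinates $z_e$ which vanish are exactly those for which $\mu_e$ is least. It follows that $(\mu,w)$ is injective on the topological $4$-manifold $Z'/T$. It is therefore an open embedding.

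We use coordinates $(a,b,c)$ on the base, as follows.

- If $k=3$, work in one chamber $\mu_1\le\mu_2\le\mu_3$ at a time, and put $a=\mu_2-\mu_1$ and $c=\mu_3-\mu_2$.
- If $k=2$, work in a chamber $a=\mu_2-\mu_1\ge0$, and let $c$ be the moment map of the other circle.
- If $k=1$, put $(a,c)=\mu$.

Let $\xi\in\mathfrak t$ have moment map $a$. For $k=1$ there are no critical points. Otherwise the critical locus consists of the *axes* $z_e=z_{e'}=0$, and the discriminant $\{a=b=0\}$ is part of a line or of a tripod. When $k=3$, we call the two points $z=0$ *vertices*.

Let $G$ be the quadratic form on $\mathfrak t$ given by the squared lengths of the Killing fields. Define
$$R^2={\rm tr}\,G,\qquad \rho^2R^2=\det G,\qquad A=|\nabla\theta|^2 .$$
Since $dw$ is a contraction of $\Omega_0$, we have $A\approx\rho^2R^2$. Let $V_a,V_b,V_c$ be the lifts, normal to the fibres, of the coordinate vector fields. They commute with $T$ and preserve $\theta$.

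**Lemma 3.1.** *Fibres of $F$ meeting $U$ are compact and connected, of diameter $\lesssim1$. We have*
$$|V_a|\approx1/\rho,\qquad|V_b|\approx1/(\rho R),\qquad|V_c|\approx1/R,\qquad|\xi|\approx\rho. \tag{3.1}$$
*If $k=1$ then $\rho\approx1$, and if $k\le2$ then $R\approx1$. In the remaining cases*
$$R\approx\min\big(1,(a+c)^{1/2}+|s|^{1/3}\big),\qquad \rho^2\approx\min\big(1,a+|s|/R\big). \tag{3.2}$$

Proof. Add $1$'s to the numbers $|z_e(p)|/M_e$, $e\le k$, to make a list of three. By Lemma 2.2, $\rho(p)$ is $\approx$ the middle one and $R(p)$ is $\approx$ the largest. So $\min(1,|s|)\lesssim\rho^2R$, and
$$A\gtrsim\min(1,|s|)^{4/3}. \tag{3.3}$$
The lift of a circle $\{b={\rm const}\}$ to a level set of $\mu$, orthogonal to the orbits, has length $\int A^{-1/2}d\theta\lesssim1$. This gives the first assertion.

Near a vertex, $\phi_0$ is a smooth function of $s$ and the $|z_e|^2$, with derivatives $\lesssim1$ (Schwarz's theorem, in the linear form of [19]). Hence we may take
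$$\mu_e=\beta_e|z_e|^2,$$
where the $\beta_e$ are smooth and invariant, and $\beta_e\approx1$ within distance $\lambda^{-C}$ of the vertex. There $R^2\approx\mu_3$, $\rho^2\approx\mu_2$ and $\mu_1\mu_2\mu_3\approx|s|^2$. This gives (3.2) and $|\xi|\approx\rho$. Near other points of an axis, the same argument applies to $z_1,z_2$. The rest of (3.1) follows from the formula for $A$ and by inverting $G$.

Away from these neighbourhoods $\rho\approx1$, and away from the vertices $R\approx1$. This proves the lower bounds in (3.2). For the upper bounds, suppose $a$ and $|s|$ are small. Moving first $s$ and then $a$ to zero, we reach an axis along a path of length $\lesssim|s|^{1/3}+a^{1/2}$. If $k=3$ and $c$ is small too, a further path of length $\lesssim c^{1/2}$ reaches a vertex. So the local computation applies. $\bullet$

Three consequences will be used repeatedly.

First, the smooth fibres have *bounded geometry at scale $\rho$*. Magnify the ball of radius $\lambda^{-C}\rho$ about a point by $1/\rho$, with $\rho$ and $R$ evaluated at the centre. Then $a/\rho^2$, $b/(\rho^2R)$ and $c/(\rho R)$ have derivatives $\lesssim1$, and the wedge of their differentials has norm $\gtrsim1$. So the normal exponential map and Moser's argument give $T$- and $\tau$-equivariant Weinstein neighbourhoods $\{|\alpha|\le\lambda^{-C}\rho\}\subset T^*L$ of the fibres. They obey the same bounds, including in their dependence on the fibre. In particular, differentiating along one of the lifts $V$ costs a factor $\lesssim|V|/\rho$.

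Second, let $L_c$ be the singular fibre over $(0,0,c)$. It is the union of $L_c^+=\{0\le\theta\le\pi\}$ and $\sigma L_c^+=\tau L_c^+$. Near an axis these are given by
$$\sqrt{\beta_2}\,\bar z_2=\pm\sqrt{\beta_1}\,z_1z_3/|z_3|,$$
with $z_3/|z_3|$ omitted if $k=2$. Unless $L_c$ passes through the vertices, they are thus smooth copies of $S^1\times S^2$ meeting cleanly in two circles. In all cases the pair has bounded geometry at the larger scale $R$. Differentiating it in $c$ costs a factor $\lesssim R^{-2}$.

Third, on any fibre ${\rm Re}\,\Omega_0$ is $d\theta$ times Haar measure on $T$. We identify $3$-forms with functions, and take divergences, using this volume form. The linearization of the special Lagrangian equation is then $\alpha\mapsto{\rm div}\,\alpha$, as in [20]. Put $\mathcal L\psi={\rm div}\,d\psi$. Trivialize along curves orthogonal to the orbits, and expand in characters $n$ of $T$. Then
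$$(\mathcal L\psi)_n=(A\psi_n')'-q_n\psi_n,\qquad q_n=G^{-1}(n,n), \tag{3.4}$$
where a prime denotes $d/d\theta$.

We now set up the perturbation problem. The $T^3$-orbits in the various components of $X^{gen}$ are permuted by the deck group, so their periods agree up to sign. Multiply $\Omega$ by the phase near $1$ which makes these periods real. It differs from $1$ by less than $\eta$, and it does not depend on $U$.

By Proposition 2.3 and Moser's argument there is a $\Gamma$-equivariant map $\Xi$ with $\Xi^*\omega=\omega_0$. It differs from the identity by $\lesssim\eta$, together with its derivatives. Write
$$\Xi^*{\rm Im}\,\Omega={\rm Im}\,\Omega_0+\Theta,\qquad|\nabla^j\Theta|\lesssim\eta .$$
In §§4–5 we call an $\omega_0$-Lagrangian *special* if this form vanishes on it.

The ball $U$ meets $X^{gen}$ by (1.1). There the fibres of $F$ are within $C^1$-distance $\lesssim\eta$ of $T^3$-orbits, by Proposition 2.3. So the closed form $\Theta$ has integral zero on every fibre. Using $\tau$, it also has integral zero on every $L_c^+$.

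## §4. Perturbing the Singular Fibres.

**Proposition 4.1.** *For each singular fibre $L_c$ there is a $\Gamma$-equivariant isotopy $\Phi^r_c$, $0\le r\le1$, Hamiltonian away from the vertices, such that $\Phi_c^1(L_c)$ is special. It depends continuously on the point of the discriminant, and for $j\ge0$*
$$|\nabla^j(\Phi_c^r-{\rm id})|\lesssim\eta R^{1-j},\qquad|\nabla^j\partial_c\Phi_c^r|\lesssim\eta R^{-1-j}. \tag{4.1}$$

Proof. We first work on $L_c^+$, with functions invariant under $T[2]$ and $\sigma\tau$. Let $\gamma=0$ or $2$. On the fibre through the vertices we use only $\gamma=2$. Suppose that $\int u=0$ and that $u$ is bounded by $R^{\gamma-2}$ in a Hölder norm at scale $R$. We claim that $\mathcal L\psi=u$ has a solution, unique up to a constant, with $d\psi\lesssim R^{\gamma-1}$ in the Hölder norm with one more derivative.

For the mode $n=0$ we have $A\psi_0'=\int_0^\theta u_0$. By (3.2), for $\theta\le\pi/2$ this is $\lesssim\theta R^{\gamma-2}\lesssim\rho^2R^{\gamma-1}$. Hence $|d\psi_0|\lesssim R^{\gamma-1}$.

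For the other modes, let $N$ be the $L^2(T)$-norm of $\psi-\psi_0$ on the orbits. Let $q$ be the least $q_n$ over the non-zero *even* characters $n$, the only ones which occur. Then
$$\mathcal LN\ge qN-CR^{\gamma-2},\qquad q\gtrsim R^{-2}.$$
If $\gamma=0$ or $R\approx1$, the maximum principle gives $N\lesssim R^\gamma$.

Otherwise, scale the $z_e$ so that the metric is standard at a vertex. In the Euclidean metric $q|z|^2\ge4$ everywhere, and $q|z|^2=8$ where $|z_1|=|z_2|=|z_3|$. On $L_c$ the $|z_e|$ are nearly equal when $c/|z|^2$ is small. Also $|z|^2$ has Laplacian $6$ on a Euclidean minimal $3$-fold. So there are a constant $C_1$ and a radius $r_1\approx1$ such that
$$\mathcal L|z|^2\le\tfrac{13}2,\qquad q\,(|z|^2+C_1c)\ge7\qquad\text{for }|z|\le r_1 .$$
Let $h=\min(|z|^2+C_1c,\,r_1^2)$ near each vertex, and $h=r_1^2$ elsewhere. Then $h\approx R^2$ and $\mathcal Lh\le\frac{13}{14}qh$ weakly. The maximum principle gives $N\lesssim R^2$. On the fibre through the vertices, one solves for these modes on an exhaustion, with the same barrier. Schauder estimates at scale $R$ now prove the claim.

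The equation for the graph of $d\psi$ to be special has the form
$$\mathcal L\psi=O(\eta)+O\big((|d\psi|/R+|\nabla d\psi|)^2\big),$$
with constants $\lesssim1$, and its right side has integral zero. The case $\gamma=2$ and the contraction principle give a unique small invariant solution $\psi$, with $|\nabla^j\psi|\lesssim\eta R^{2-j}$ for $j\ge1$. Differentiating the equation in $c$ gives a right side $\lesssim\eta R^{-2}$. The case $\gamma=0$ then yields $|\nabla^j\partial_c\psi|\lesssim\eta R^{-j}$ for $j\ge1$. By uniqueness, the solutions on the three legs of a tripod converge to the solution at its centre.

Now we use the reflection. Let $L^r$ be the graph of $r\,d\psi$. It is invariant under $(z_1,z_2)\mapsto(-z_1,-z_2)$. So it still meets the fixed locus of this involution, which is the pair of axes $z_1=z_2=0$, in two circles. But $\sigma$ fixes these axes pointwise. Thus $\sigma L^r$ contains the same two circles. Since the perturbation is $C^1$-small at scale $R$, the submanifolds $L^r$ and $\sigma L^r$ meet cleanly in these circles and nowhere else. At the centre of the tripod they meet only at the vertices.

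The isotopies $L^r$ and $\sigma L^r$ are generated by $\psi$ and $\psi\circ\sigma$, and these functions agree on the circles. It remains to extend them to one Hamiltonian.

Choose $\kappa\approx1$ with $\kappa R^3\le1$. Let $H_0$ be the ambient function obtained by evaluating the mode $\psi_0$ at $\theta=\kappa R^3$. On $L^r$, the difference $\psi-H_0$ and its $c$-derivative satisfy the above bounds for $j=0$ as well. Extend this difference from $L^r\cup\sigma L^r$, cutting off at distance $\lambda^{-C}R$. Away from the circles use nearest point projection. Near them use coordinates $(v_1,v_2,v_3)$, at scale $R$ and smooth in $c$, along the first branch, the second branch and the circle. In these coordinates a function $u$ on the union extends by
$$u(v_1,0,v_3)+u(0,v_2,v_3)-u(0,0,v_3).$$
Add back $H_0$ and average over $\Gamma$. The result $H$ satisfies $|\nabla^jH|\lesssim\eta R^{2-j}$ and $|\nabla^j\partial_cH|\lesssim\eta R^{-j}$ for $j\ge1$. Its flow is the required isotopy. $\bullet$

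## §5. Perturbing the Smooth Fibres.

Let $L$ be the smooth fibre over $y=(a,b,c)$. Let $\delta$ and $R_0$ be the values of $\rho^2$ and $R$ at $\theta=0$. By (3.2), for $|\theta|\le\pi/2$,
$$R\approx R_0+|\theta|^{1/3},\qquad\rho^2\approx\delta+|\theta|/R. \tag{5.1}$$
Thus $L$ has necks of radius $\sqrt\delta$ at $\theta=0$ and $\pi$. Everything in this section is invariant under $\tau$, which exchanges the necks.

For a tensor $u=\sum u_n$ on $L$, decomposed under $T$, put
$$[u]=\sum_n(1+|n|)^3\sup_L|u_n| .$$
This norm is submultiplicative. If $[u]\le1$, then a smooth function of $u$, whose derivatives in $u$ and along $T$ are $\lesssim1$, has norm $\lesssim1$. Indeed, $[u]$ controls three derivatives along $T$. This bounds $\sum_n\sup|\cdot_n|$ for any such function, and the chain rule then gives the weighted sum.

Let $W$ be one of the weights $1$ and $1/R$. Put $\theta_0=\pi/2$, and $\theta_n=\min(1,R_0^3/|n|^2)$ for $n\ne0$. For $1$-forms $\alpha$ and functions $u$ define
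$$\|\alpha\|_W=[\rho\alpha/W]+[\rho^2\nabla\alpha/W],$$
$$\|u\|_W=[\rho^2u/W]+\sum_{n(\xi)=0}(1+|n|)^3\sup_{|\theta|\le\theta_n}\frac1{RW}\Big|\int_0^\theta u_n\Big| .$$
The last term prevents a logarithmic loss across the necks. It costs nothing on divergences:
$$\|{\rm div}\,S\|_W\lesssim[\rho S/W]+[\rho^2\,{\rm div}\,S/W]. \tag{5.2}$$
To see this, suppose $|S_n|\le W/\rho$. The derivative in $\theta$ contributes boundary terms $\sqrt A\,|S_n|\lesssim RW$. For $n\neq0$, (5.1) shows that the derivatives along $T$ contribute $\lesssim\int_0^{\theta_n}|n|W/(\rho R)\,d\theta\lesssim R_0W$.

Let $\mathcal A$ be the space of $\tau$-invariant closed forms $\alpha=\sum d\psi_n$ of finite norm. The mode $\psi_0(\theta)$ may be multivalued, but we require $\psi_0'(0)=0$.

**Lemma 5.1.** *If $u$ is $\tau$-invariant, $\|u\|_W<\infty$ and $\int_Lu=0$, then there is a unique $\alpha\in\mathcal A$ with ${\rm div}\,\alpha=u$. It satisfies $\|\alpha\|_W\lesssim\|u\|_W$, uniformly in $L$.*

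Proof. We treat one mode at a time, normalized so that its contribution to $\|u\|_W$ is $(1+|n|)^3$. For $n=0$ the solution is $A\psi_0'=\int_0^\theta u_0$, and the estimate is immediate.

For $n\ne0$ the equation (3.4) is uniquely solvable, since $q_n>0$. On arcs of length $\lambda^{-C}\rho$ its coefficients vary by bounded factors. The interior estimate for this ordinary differential equation gives, uniformly in $n$,
$$\rho|d\psi_n|+\rho^2|\nabla d\psi_n|\lesssim\sup(|\psi_n|+\rho^2|u_n|), \tag{5.3}$$
with the supremum taken over such an arc.

There is a function $h\approx W$ with $(Ah')'\le\frac12q_nh$ for all $n\ne0$. If $W\approx1$, take a constant. Otherwise take on $[0,\pi]$
$$h=\lambda^C+\min\Big(\lambda^{-C}/R_0,\ \int_\theta^{\pi/2}A^{-1}\cos\theta\,d\theta\Big).$$
Here $A\approx(\sin\theta)^{4/3}$ where $\sin\theta\ge R_0^3$. So $h\approx1/R$, $h$ is constant near the necks, and $(Ah')'\le1$. The maximum principle now shows:

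$(*)$ *if $|u_n|\lesssim q_nW$, then $|\psi_n|\lesssim W$.*

If $n(\xi)\ne0$, then $q_n\gtrsim\rho^{-2}$, and $(*)$ and (5.3) finish the proof. If $n(\xi)=0$, then $q_n\approx|n|^2/R^2$. This is $\gtrsim\rho^{-2}$ for $|\theta|\ge\theta_n/2$, and it is so everywhere if $\delta'=\delta R_0/\theta_n\ge1$.

So assume that $n(\xi)=0$ and $\delta'<1$, and put $\theta=\theta_nv$. On $|v|\le1$ we have $R\approx R_0$, and we divide by the value of $W$ at the neck. The equation becomes $(\tilde A\psi_v)_v-\tilde q\psi=\tilde u$, with
$$\tilde A\approx\delta'+|v|,\qquad\tilde q\approx1,\qquad|\tilde u|\lesssim1/\tilde A,\qquad\Big|\int_0^v\tilde u\Big|\lesssim1 .$$

Solve $(\tilde A\psi^1_v)_v=\tilde u$ with $\psi^1(\pm1)=0$. Then $\tilde A\psi^1_v$ is $\int_0^v\tilde u$ minus a weighted average of the same function. So it is $\lesssim1$, and
$$|\psi^1|\lesssim\log\frac4{\delta'+|v|}.$$
Next solve $(\tilde A\psi^2_v)_v=\tilde q\psi^1$ with zero initial data at $v=0$. As the logarithm is integrable, $|\psi^2|\lesssim1$.

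Subtract from $\psi$ the function $\psi^1+\psi^2$, cut off in $\frac12\le|v|\le1$. The remainder satisfies the hypothesis of $(*)$. Hence $\psi$ obeys the same logarithmic bound on $|v|\le1$, and (5.3) gives the required estimate on the rest of $L$. Integrating the equation inwards from $v=1$ gives $|\tilde A\psi_v|\lesssim1$. Finally $\rho^2q_n\approx\delta'+|v|$, so the logarithm is absorbed in every derivative along $T$. The remaining second derivative is bounded by the equation. $\bullet$

**Theorem 5.2.** *There is a bi-Lipschitz open embedding $\Psi$, defined on the union of the fibres of $F$ meeting $U$, with*
$$|\Psi-{\rm id}|+|D\Psi-{\rm id}|\lesssim\eta,$$
*which takes every fibre of $F$ to a special Lagrangian cycle. Smooth fibres go to smooth tori, $C^1$-close to them, and $\Psi=\Phi_c^1$ on $L_c$.*

Proof. Let $\chi$ be a cutoff function of $a+|b|$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\Phi_y=\Phi_c^\chi$, or the identity if $\chi=0$ or $k=1$. Where $\chi\ne1$ we have $\rho\approx1$. Define $\Theta_y$ by
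$$\Phi_y^*({\rm Im}\,\Omega_0+\Theta)={\rm Im}\,\Omega_0+\Theta_y.$$
By (4.1),
$$|\nabla^j\Theta_y|\lesssim\eta R^{-j},\qquad|\nabla^j\partial_c\Theta_y|\lesssim\eta R^{-2-j}.$$
The Killing fields have length $\lesssim R$, so the same bounds hold after Lie differentiation along $T$. All our other data are $T$-invariant. Thus the pointwise estimates below also hold in the norm $[\,\cdot\,]$.

*Existence.* Pull back ${\rm Im}\,\Omega_0+\Theta_y$ by the graph of $\alpha\in\mathcal A$. This gives a function of integral zero,
$$\mathcal E(\alpha)=\mathcal E(0)+{\rm div}\,\alpha+\mathcal Q(\alpha).$$
By the homotopy formula, $\mathcal Q(\alpha)={\rm div}\,S(\alpha)$. Both $\mathcal Q$ and $S/\rho$ are smooth functions of $(\alpha/\rho,\nabla\alpha)$. They vanish at zero, and their first derivatives there are $\lesssim\eta$. Since $\rho^2\gtrsim\delta$, (5.2) shows that on the ball $\|\alpha\|_1\le\eta^{1/2}\delta$ the derivative of $\mathcal Q$ has norm $\lesssim\eta^{1/2}$, for either weight $W$.

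We claim that
$$\|\mathcal E(0)\|_1\lesssim\eta\delta. \tag{5.4}$$
This is clear if $\chi\ne1$. If $\chi=1$, then $\Theta_y$ vanishes on $L_c$. Where $\rho^2\ge\lambda^C\delta$, the fibre $L_c$ is the graph over $L$ of a $T$-invariant form $\alpha_*$. By (3.1) and (3.2),
$$|\alpha_*|+\rho|\nabla\alpha_*|\lesssim a/\rho+|b|/(\rho R)\lesssim\delta/\rho .$$
Comparing the restrictions of $\Theta_y$ to $L$ and to this graph, we get $|\mathcal E(0)|\lesssim\eta\delta/\rho^2$. The homotopy formula also writes $\mathcal E(0)$ there as the divergence of a field of size $\lesssim\eta\delta/\rho$. The rest of $L$ has $\rho^2\approx\delta$, has $\theta$-length $\lesssim\delta R_0$, and has $|\mathcal E(0)|\lesssim\eta$. The argument for (5.2) now gives (5.4).

By Lemma 5.1 and the contraction principle, the ball contains a unique $\alpha_y$ with $\mathcal E(\alpha_y)=0$, and $\|\alpha_y\|_1\lesssim\eta\delta$. Define $\Psi$ on $L$ to be the graph map of $\alpha_y$ followed by $\Phi_y$. Its image is a $C^1$ special Lagrangian, hence smooth [11].

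By uniqueness the definitions agree on the walls between chambers. As $|\alpha_y|\lesssim\eta\sqrt\delta$, the map $\Psi$ extends continuously to $L_c$ by $\Phi_c^1$. Along the fibres we already have $|D\Psi-{\rm id}|\lesssim\eta$.

*Derivatives across the fibres.* Let $V$ be one of $V_a,V_b,V_c$. Its flow identifies nearby fibres with $L$ and preserves $\mathcal A$. Denote the corresponding derivative by a dot. By the implicit function theorem and Lemma 5.1,
$$\|\dot\alpha_y\|_W\lesssim\|\dot{\mathcal E}(\alpha_y)\|_W,$$
where $\alpha$ is held fixed on the right. We shall show that
$$|\dot\alpha_y|\lesssim\eta|V|. \tag{5.5}$$
This is immediate where $\rho\approx1$ on all of $L$, so we may assume $\chi\equiv1$ near $y$.

Let $V=V_a$ or $V_b$. Then $\Theta_y$ does not vary. So $\dot{\mathcal E}$ is the exterior derivative of the $2$-form obtained by contracting ${\rm Im}\,\Omega_0+\Theta_y$ with the velocity of the graph. This $2$-form differs by $\lesssim\eta|V|$ from $\iota(V){\rm Im}\,\Omega_0|_L$, which is closed. Also $|\dot{\mathcal E}|\lesssim\eta|V|/\rho$. By (3.1) and (5.2), we get $\|\dot{\mathcal E}\|_W\lesssim\eta$, with $W=1$ for $V_a$ and $W=1/R$ for $V_b$. This gives (5.5).

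Let $V=V_c$. Now the singular fibre $L_c$ moves along with $L$, and $\Theta_y$ continues to vanish on it. So we may differentiate the expressions used above for $\mathcal E(0)$ and $\mathcal Q(\alpha_y)$. Each has norm $\lesssim\eta\delta$. Differentiation costs a factor $\lesssim1/(\rho R)\lesssim1/(\sqrt\delta R_0)$. Hence
$$|\dot\alpha_y|\lesssim\frac{\eta\sqrt\delta}{R_0\,\rho}\lesssim\frac\eta R .$$
For the last step, use $\sqrt\delta\lesssim\rho$ and $R\approx R_0$ where $|\theta|\le R_0^3$. Elsewhere use $\sqrt\delta\lesssim R_0$ and $\rho\approx R$. This proves (5.5). The variation of $\Phi_y$ contributes $\lesssim\eta/R$ as well, by (4.1).

The three normalized lifts have determinant $\approx1$. So $|D\Psi-{\rm id}|\lesssim\eta$ off the singular fibres and chamber walls. Since $\Psi$ is continuous, $\Psi-{\rm id}$ has Lipschitz constant $\lesssim\eta$ in each chart of Lemma 2.2. It moves points much less than the radius of these charts. So $\Psi$ is a bi-Lipschitz open embedding. $\bullet$

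## §6. The Global Fibration and the McLean Metric.

*Proof of Theorem 1.3.* For each ball $U$, the map $\Xi\circ\Psi$ carries $F$ to a fibration of a neighbourhood of a slightly smaller ball. Its fibres are special Lagrangian for the Ricci-flat structure $\omega,\Omega$. They vary continuously in the Hausdorff topology, because $F$ is open and proper there. Cover $X_t$ by a bounded number of the concentric balls of half the radius. We must show that two such fibrations agree on any ball $U'$ of fixed small radius in their common domain.

By (1.1), $U'$ contains a point of $X^{gen}$. The two fibres $L_1,L_2$ through it are within $C^1$-distance $\lesssim\eta$ of one $T^3$-orbit. In a Weinstein neighbourhood of $L_1$, the nearby fibres of the first fibration are graphs of closed $1$-forms. Their classes cover a ball of radius $\lambda^{-C}$ in $H^1(L_1,{\bf R})$, since they differ by $\lesssim\eta$ from the action coordinates of $F$. One of them therefore has the same class as $L_2$. The difference of the two forms is $d\psi$, where $\psi$ solves a linear elliptic equation without zeroth order term. By the maximum principle $\psi$ is constant. So $L_2$ is a fibre of the first fibration, and $L_1=L_2$.

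Remove from $U'$ the singular fibres of both fibrations. These form a closed set of Hausdorff dimension at most $4$, so what remains is connected and dense. The subset on which the two fibres coincide is non-empty and closed. It is also open. Indeed, by McLean's theorem [20] the special Lagrangians near a smooth torus form a $3$-manifold, and by invariance of domain they are all fibres of each fibration. Hence the fibrations agree on a dense subset of $U'$, and by continuity on all of it.

We obtain a map $f$ from $X_t$ to a compact topological $3$-manifold $B_t$. Since $\Psi$ is bi-Lipschitz, a non-zero infinitesimal deformation of a smooth fibre has no zeroes. So $f$ is a smooth submersion over $B_t\setminus\Delta$, for McLean's smooth structure. Any loop in $B_t$ can be pushed off $\Delta$ and lifted to a loop in $X_t$. Hence $B_t$ is simply connected, and it is $S^3$ by Perelman's theorem [21].

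The fibres are described in §3 and Proposition 4.1. The vertices are the $64$ points where one $u_i$ is $\pm1$ and the others are $0$ or $\infty$. They lie in pairs on $32$ fibres. Finally, the class of the fibre is that of a torus on which $|u_1|,|u_2|,|u_3|$ are constant and $u_0$ is near $0$ or $\infty$. This torus returns to itself as $\arg t$ increases by $2\pi$. $\bullet$

*Proof of Theorem 1.4.* We have seen that $B_t\setminus\Delta$ is open in the moduli space. It is connected. It is closed because a limit of fibres is a fibre. Let $d_B$ be its McLean distance.

Along a path of minimal submanifolds, the normal flow preserves the volume form. By the Cauchy–Schwarz inequality, the mean length of its trajectories is at most the McLean length of the path. So $d_B$ is at least the distance between the two fibres in $X_t$.

For the reverse inequality, work first in the rescaled metric. By (3.1) and (3.3), the squared McLean norms of $\partial_a,\partial_b,\partial_c$ are
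$$\lesssim\int A^{-1}d\theta\lesssim1+|b|^{-1/3}.$$
Join two base points at coordinate distance $\ell$ by a path which crosses over at a height $|b|\ge\ell$. This gives $d_B\lesssim\ell+\ell^{5/6}$. With the lower bound, it shows that $B_t$ is the completion of $B_t\setminus\Delta$. Since $|dF|\lesssim1$, we also get $|df|\lesssim1+|b|^{-1/6}$ for the operator norm.

On $X^{gen}$ both the metric and the fibration are $T^3$-invariant up to errors $\lesssim\eta$. So $|df|\le1+\eta^{1/2}$ there. The complement of $X^{gen}$ has measure $O(\epsilon^{1/4})$. In each chart $\mu$ ranges over a set of area $\lesssim\epsilon^{-2}$, and the image of $\nu$ is $\lesssim\epsilon^3(1+|b|^{-1/3})\,d\mu\,db$. Therefore
$$\int_{X_t}\max(|df|-1,0)\,d\nu\lesssim\epsilon^{1/4}. \tag{6.1}$$

Return to the metric $g$, with distance $d$. Let $p,p'\in X_t$ and $r=\epsilon^{1/60}$. Almost every minimizing geodesic avoids the singular fibres. Apply the segment inequality ([4], Theorem 2.11) to (6.1). It gives such a geodesic from $B_r(p)$ to $B_r(p')$ whose length is increased under $f$ by $\lesssim\epsilon^{1/4}r^{-12}\le r$. The images of the two balls have $d_B$-diameter $\lesssim r$, and the fibres have diameter $\lesssim\epsilon$. Hence
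$$|d_B(f(p),f(p'))-d(p,p')|\lesssim\epsilon^{1/60}.$$
As $f$ is surjective, the theorem follows. $\bullet$

## §7. What Remains Open.

*Remarks 7.1.* (1) Theorem 1.3 is consistent with the picture of Joyce [14], which concerns generic metrics. The reflections keep the discriminant in codimension two. This is why we use a symmetric pencil and polarizations pulled back from $Y$.

(2) All the vertices here are positive. The quintic also has negative vertices, where the discriminant is expected to thicken. The perturbation arguments of §§4–5 do not apply to it.

(3) We have proved the existence half of the SYZ conjecture for this family. We have not constructed a dual special Lagrangian fibration on a mirror. Likewise, Theorem 1.4 gives the first assertion of Conjecture 5.2 of [8]. The second assertion, on the Monge–Ampère structure of the common limit, is the conjecture of Gross–Wilson and Kontsevich–Soibelman, and is not treated here.
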